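\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\eps{\varepsilon}

\begin{document}

\title[Logarithmic half-space theorems]{Logarithmic half-space theorems for the Allen-Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-constant entire solution of the Allen-Cahn equation whose zero level set lies in $\{x_n\ge-g(|x'|)\}$ is one-dimensional as soon as $g(r)-\frac1{\sqrt2}\ln r\to-\infty$. This condition is optimal in every dimension $n\ge4$. A one-sided bound by $k\ln|x'|$ forces the energy density at infinity to be an integer not larger than $1+\sqrt2\,k$. In $\R^3$ we construct two-end solutions with growth rate less than $\sqrt2$, which disproves a conjecture of Gui, Liu and Wei.
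\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec1}

Let $n\ge2$ and let $u$ be a classical solution of
\begin{equation}\label{AC}
-\Delta u=u-u^3,\qquad x=(x',x_n)\in\R^{n-1}\times\R .
\end{equation}
The model solutions are $H(x\cdot\nu+a)$, where $H(s)=\tanh(s/\sqrt2)$, $|\nu|=1$ and $a\in\R$. We call them \emph{planar}. Much of the theory of~\eqref{AC} concerns conditions which force a solution to be planar. In De Giorgi's conjecture the condition is monotonicity, see \cite{GG,AmC,S,DKW}, and see \cite{CFFFS,LLW} for recent progress on stable solutions.

Here we only prescribe the position of the set $\{u=0\}$. Farina~\cite{F03} showed that a non-constant solution is planar if this set lies in a slab. Hamel, Liu, Sicbaldi, Wang and Wei~\cite{HLSWW} replaced the slab by a half-space when $n\le3$, in analogy with the theorem of Hoffman and Meeks~\cite{HM} on minimal surfaces. Lee~\cite{Lee} has recently extended their result to all dimensions by the moving plane method. Our main result says how far the half-space can be enlarged.

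\begin{theorem}\label{main}{\rm(Logarithmic half-space theorem)}
Let $u$ be a non-constant solution of~\eqref{AC} such that
\[
\{u=0\}\subset\{x_n\ge-g(|x'|)\},
\]
where $g:[0,+\infty)\to\R$ is locally bounded and satisfies, as $r\to+\infty$,
\[
\begin{array}{ll}
g(r)\le o(r)&\text{if }n=2,\\[3pt]
g(r)\le\frac1{\sqrt2}\ln r+O(1)&\text{if }n=3,\\[3pt]
g(r)-\frac1{\sqrt2}\ln r\to-\infty\quad&\text{if }n\ge4.
\end{array}
\]
Then $u(x)=H(\pm x_n+a)$ for some $a\in\R$.
\end{theorem}

No energy bound, stability or symmetry is assumed. The half-space theorems of~\cite{HLSWW,Lee} are the case of a constant $g$, and they are not used in the proof. For $n=2$ the condition is optimal, since there are four-end solutions with ends of arbitrarily small slope~\cite{DKPW}. For $n\ge3$ we have the following examples.

\begin{theorem}\label{examples}
Let $n\ge3$. For every small $\eps>0$ there is a solution of~\eqref{AC}, depending only on $|x'|$ and $|x_n|$, such that $u(0)=1-\eps$ and $\{u=0\}=\{|x_n|=f(|x'|)\}$. As $r\to+\infty$,
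\begin{enumerate}
\item if $n\ge4$, then $f(r)=\frac1{\sqrt2}\ln r+O(1)$;
\item if $n=3$, then $f(r)=k_\eps\ln r+c_\eps+o(1)$, where
\[
k_\eps=\sqrt2\,\Big(1-\frac{1+o(1)}8\,\eps^2|\ln\eps|\Big)\quad\text{as }\eps\to0 .
\]
\end{enumerate}
\end{theorem}

By translating these solutions upwards, we see that Theorem~\ref{main} is optimal for every $n\ge4$: it fails for $g(r)=\frac1{\sqrt2}\ln(1+r)-M$, however large $M$ is.

Solutions with two logarithmic ends governed by the Liouville equation were first obtained by Agudelo, del Pino and Wei~\cite{ADW3,ADW}, by gluing. We give a different construction, and the main new point of Theorem~\ref{examples} is the expansion of $k_\eps$. In $\R^3$, Gui, Liu and Wei~\cite{GLW} obtained axially symmetric two-end solutions with any growth rate $k>\sqrt2$, and excluded the rates $k\le1/\sqrt2$. Liang and Yang~\cite{LY} extended the latter result to solutions with two catenoidal ends without symmetry. It is conjectured in~\cite[after Theorem~2]{GLW} that the rates in $(1/\sqrt2,\sqrt2]$ do not occur either, and the solutions of~\cite{ADW3} are described there as having rates slightly above $\sqrt2$. For our family the correction has the opposite sign, so the conjecture is false.

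The first step towards Theorem~\ref{main} is an energy bound. By Modica's monotonicity formula~\cite{M89}, the density at infinity
\[
\Theta=\lim_{R\to+\infty}\frac{3}{2\sqrt2\,\omega_{n-1}R^{n-1}}\int_{B_R}\Big(\frac{|\nabla u|^2}2+\frac{(1-u^2)^2}4\Big)\in(0,+\infty]
\]
exists for every non-constant solution. Here $B_R=B_R(0)$ is the ball of radius $R$ and $\omega_{n-1}$ is the volume of the unit ball of $\R^{n-1}$, so that planar solutions have density $1$. We also set
\[
\kappa=\liminf_{R\to+\infty}\ \frac1{\ln R}\ \min_{|\nu|=1}\ \max\big\{x\cdot\nu:\ u(x)=0,\ |x|\le R\big\}\in[0,+\infty].
\]
An upper bound for $\kappa$ involves only a sequence of radii, and the direction may change with the radius.

\begin{theorem}\label{density}
Let $u$ be a non-constant solution of~\eqref{AC} with $\kappa<+\infty$. Then $\Theta$ is a positive integer, and
\[
\Theta\le1+\sqrt2\,\kappa .
\]
\end{theorem}

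\begin{corollary}\label{hull}
Let $u$ be a solution of~\eqref{AC} which is neither constant nor planar, and let $0<k<1/\sqrt2$. Then, for all large $R$, the convex hull of $\{u=0\}\cap\overline{B_R}$ contains $B_{k\ln R}$. The constant $1/\sqrt2$ is optimal for all $n\ge4$.
\end{corollary}

The idea behind these results comes from the Toda system, which describes nearly parallel layers~\cite{DKPW}. The mean height of the layers is harmonic, while their gaps are on average at least $\sqrt2\ln r$. So the lowest of $N$ layers must descend to depth $\frac{N-1}{\sqrt2}\ln r$. We make this rigorous for arbitrary solutions by means of a weighted monotonicity formula. As in~\cite{Lee}, we also use theorems of Hutchinson and Tonegawa~\cite{HT} and of Wang~\cite{W}.

\begin{remark}{\rm
For $n=3$, let $k_*$ be the supremum of the numbers $k$ such that the conclusion of Theorem~\ref{main} holds whenever $g(r)\le k\ln r+O(1)$. Our results give $1/\sqrt2\le k_*<\sqrt2$. Thus the value $\sqrt2$ predicted by the Liouville equation is not the threshold. We do not determine $k_*$, and $n=3$ is the only dimension in which the threshold is left open.}
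\end{remark}

\noindent{\bf Outline of the paper.} Theorem~\ref{density} and Corollary~\ref{hull} are proved in Section~\ref{sec2}, and Theorem~\ref{main} in Section~\ref{sec3}. The examples are constructed in Section~\ref{sec4}.

\section{The density bound in general dimension: proof of Theorem~\ref{density} and its corollary}\label{sec2}

\emph{In all the proofs we replace $u(x)$ by $u(\sqrt2\,x)$.} Then $H$ becomes $\tanh$, the rates $1/\sqrt2$ and $\sqrt2$ become $1/2$ and $1$, and the inequality of Theorem~\ref{density} reads $\Theta\le1+2\kappa$. The equation becomes
\[
\Delta u=F'(u)=-2uh,\qquad h=1-u^2,\qquad F(u)=h^2/2,
\]
and the energy of $\tanh$ is $\sigma=4/3$. Subscripts on $u$ and $w$ denote derivatives, and $\nabla'$, $\Delta'$, $D'^2$ act on $x'$.

A non-constant solution satisfies $|u|<1$ and has zeros, see~\cite[Section~1]{HLSWW}. Write $u=\tanh w$, so that $e^{-2|w|}\le h\le4e^{-2|w|}$. Modica's inequality~\cite{M85} says that $|\nabla u|\le h$, that is, $|\nabla w|\le1$. Since $\Delta w=-2u(1-|\nabla w|^2)$, interior estimates give $|D^2w|\le C$. Set
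\[
\E=\tfrac12|\nabla u|^2+F(u)\le h^2,\qquad Q=F(u)-\tfrac12|\nabla u|^2\ge0 .
\]
The tensor $T=\E\,{\rm Id}-\nabla u\otimes\nabla u$ is divergence free and nonnegative, and
\[
\tau:=T_{nn}=\E-u_n^2=Q+|\nabla'u|^2\ge F(u)(1-w_n^2).
\]
The last inequality and the bounds on $\nabla w$ and $D^2w$ show that
\begin{equation}\label{crit}
w_n(x',s_*)=0\quad\Longrightarrow\quad e^{-4|w(x',s_*)|}\le C\int_{s_*-1}^{s_*+1}\tau(x',s)\,ds .
\end{equation}

Let $d(x)={\rm dist}(x,\{u=0\})$. Sliding a Dirichlet eigenfunction as in~\cite[Section~2]{HLSWW} gives $|u|\ge2/3$ where $d\ge C(n)$. On that set $\Delta(1-|u|)\ge2(1-|u|)$. Let $\Gamma$ be the radial solution of $\Delta\Gamma=2\Gamma$ with $\Gamma(0)=1$. Since $\Gamma(x)\ge ce^{|x|}$, comparison with $\Gamma$ yields
\begin{equation}\label{decay}
h\le Ce^{-d},\qquad d\le2|w|+C,
\end{equation}
with $C=C(n)$.

For $t>0$ let $G_t(x)=(4\pi t)^{-(n-1)/2}e^{-|x|^2/4t}$, and let $\gamma_t$ be the probability measure $G_t(x',0)\,dx'$ on $\R^{n-1}$. We shall often use that $(1+|x|/\sqrt t)^mG_t\le C_mG_{2t}$. The next formula is a stationary, weighted form of those of Huisken~\cite{Hu} and Ilmanen~\cite{I}.

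\begin{proposition}\label{mono}
If $\psi\in C^2(\R)$ and $\psi''$ has polynomial growth, then
\begin{equation}\label{formula}
\frac d{dt}\int\psi(x_n)\,\E\,G_t=\int\psi''(x_n)\,\tau\,G_t+\int\psi(x_n)D_t,
\end{equation}
where $D_t=\big(\frac Q{2t}+\frac{(x\cdot\nabla u)^2}{4t^2}\big)G_t\ge0$. If $\psi$ is any nonnegative convex function of polynomial growth and $y\in\R^n$, then $\int\psi(x_n)\,\E\,G_t(\cdot-y)$ is nondecreasing in $t$.
\end{proposition}

\begin{proof}
Testing ${\rm div}\,T=0$ with $\psi\nabla G_t-G_t\nabla\psi$ gives $\int\psi\,T:D^2G_t=\int\psi''\tau G_t$. Since ${\rm tr}\,T=(n-1)\E+Q$, we have $T:D^2G_t=\E\,\partial_tG_t-D_t$. This proves~\eqref{formula}. The last assertion follows by translation and mollification.
\end{proof}

The quantity $\Theta(t)=\sigma^{-1}\int\E G_t$ is an average of the ratios which define $\Theta$, and it increases to $\Theta$. Also $G_t\le CG_s$ for $t\le s\le2t$. Hence~\eqref{formula} gives, for nonnegative convex $\psi\in C^2$ as above,
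\begin{equation}\label{tilt}
t\int\psi''(x_n)\,\tau\,G_t\le C\int\psi(x_n)\,\E\,G_{2t}.
\end{equation}

Now fix $k,a>0$. Let $R$ be large, and assume that in some orthonormal coordinates
\begin{equation}\label{hyp}
\{u=0\}\cap\overline{B_R}\subset\{x_n\ge-k\ln R\}.
\end{equation}
We use the notation
\begin{equation}\label{param}
L=\ln R,\quad t=\frac{R^2}{L^2},\quad\lambda=aL,\quad\ell=\frac L2-3\ln L,\quad I=[-(k+5)L,\lambda],
\end{equation}
and we let $I^*$ be the $1$-neighbourhood of $I$. The constants below depend neither on $R$ nor on the coordinates. By~\eqref{decay}, $\E\le CR^{-10}$ in $B_{R/2}\cap\{x_n\le-(k+5)L\}$. Outside $B_{R/2}$ we have $G_{2t}\le Ce^{-L^2/64}G_{4t}$. Therefore
\begin{equation}\label{below}
\int_{\{x_n\le-(k+5)L\}}(1+|x|)^3\,\E\,(G_t+G_{2t})\le C/R .
\end{equation}

\begin{lemma}\label{slice}
Assume~\eqref{hyp}. There is a set $\mathcal G\subset\R^{n-1}$ with $\gamma_t(\mathcal G)\ge1-CL^{-2}$ and the following properties. For $x'\in\mathcal G$, the set $\{s\in I:|w(x',s)|<\ell\}$ has at most $C$ components $J_1<J_2<\cdots$. Each of them, except possibly the last, contains a zero of $w(x',\cdot)$, and two consecutive ones are separated by a critical point of $w(x',\cdot)$. The numbers $W_i(x')=\int_{J_i}(\lambda-s)\,u_n^2(x',s)\,ds$ satisfy
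\begin{equation}\label{sumW}
\int(\lambda-x_n)_+\,\E\,G_t\le\int_{\mathcal G}\sum_iW_i\,d\gamma_t+C
\end{equation}
and
\begin{equation}\label{Wi}
W_i\le\sigma\big(\lambda+kL-2(i-1)\ell\big)_++C .
\end{equation}
Moreover, for any $b\in\R$,
\begin{equation}\label{Wb}
s\ge b-C(1+|w|)\ \text{ on }J_i\quad\Longrightarrow\quad W_i\le\sigma(\lambda-b)_++C'.
\end{equation}
\end{lemma}

\begin{proof}
Apply~\eqref{tilt} with $\psi(s)=(\lambda+2-s)_+^3$. By~\eqref{below} and $\E\le1$, the right-hand side is at most $CL^4$. Since $G_t(x)\ge\frac12G_t(x',0)$ for $x_n\in I^*$, the function $\beta(x')=\int_{I^*}\tau(x',s)\,ds$ satisfies $\int\beta\,d\gamma_t\le CL^6R^{-2}$. Hence
\[
\mathcal G=\{x':\ |x'|\le R/4,\ \beta(x')\le L^8R^{-2}\}
\]
has the required measure.

On every vertical line, $\int_I(\lambda-s)\E\,ds\le CL^2$. So the lines outside $\mathcal G$ contribute at most $C$ to the left-hand side of~\eqref{sumW}. On the other lines we use $\E=\tau+u_n^2$ on the intervals $J_i$, and $\E\le16e^{-4\ell}=16L^{12}R^{-2}$ on the rest of $I$. Together with~\eqref{below}, this gives~\eqref{sumW}.

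Let $x'\in\mathcal G$. By~\eqref{crit}, $|w|>\ell$ at every critical point of $w(x',\cdot)$ in $I$. By~\eqref{decay}, $|w|>\ell$ also at the left end of $I$. Thus $w$ is strictly monotone on each $J_i$, and it runs from $\pm\ell$ to $\mp\ell$ unless $\lambda\in J_i$. In the former case $J_i$ contains a zero at distance at least $\ell$ from both its ends, which bounds the number of components. The values of $w$ at the facing ends of $J_i$ and $J_{i+1}$ agree, so Rolle's theorem gives the critical point.

Since $u_n^2\le|w_n|\cosh^{-4}w$ and $\int_\R\cosh^{-4}=\sigma$, we get~\eqref{Wb} by taking $w$ as the variable of integration. On $J_1$ we have $-kL-s\le d\le2|w|+C$. For $i\ge2$, the zero in $J_1$ has height at least $-kL$, so $s\ge-kL+2(i-1)\ell-|w|$ on $J_i$. Now~\eqref{Wi} follows from~\eqref{Wb}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{density}$]
Let $k>\kappa$. Then~\eqref{hyp} holds along a sequence $R\to+\infty$, in coordinates which may depend on $R$. For fixed $t_0$ and large $R$, Proposition~\ref{mono} gives
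\begin{equation}\label{lower}
\int(\lambda-x_n)_+\,\E\,G_t\ge\int(\lambda-x_n)\,\E\,G_{t_0}\ge\sigma\lambda\,\Theta(t_0)-\int|x|\,\E\,G_{t_0}.
\end{equation}
Compare this with~\eqref{sumW} and~\eqref{Wi}, divide by $\sigma L$, and let first $R$ and then $t_0$ tend to $+\infty$. We obtain
\begin{equation}\label{count}
a\,\Theta\le\sum_{i\ge0}(a+k-i)_+\quad\text{for all }a>0 .
\end{equation}
In particular $\Theta<+\infty$.

Next, $\lambda\mathbf 1_{\{x_n\ge\lambda\}}\le\lambda+(-x_n)_+-(\lambda-x_n)_+$. Integrating this against $\E G_t$ and using~\eqref{below} and~\eqref{lower}, we find
\begin{equation}\label{above}
\limsup_{R\to+\infty}\int_{\{x_n\ge aL\}}\E\,G_t\le\frac{\sigma\Theta(k+5)}a\quad\text{for all }a>0 .
\end{equation}
Consider the rescaled energy measures $\mu_t=\sqrt t\,\E(\sqrt t\,x)\,dx$. By~\cite{M89}, $\mu_t(B_r)\le Cr^{n-1}$ for all $r>0$. The theorem of Hutchinson and Tonegawa~\cite[Theorem~1]{HT} states that, for bounded solutions with such a local energy bound, a subsequence of $\mu_t$ converges to $\sigma$ times the weight of a stationary integral $(n-1)$-varifold. By~\eqref{below} and~\eqref{above}, this varifold is supported in $\{x_n=0\}$. By the constancy theorem~\cite[Theorem~41.1]{Si}, it is this hyperplane with an integer multiplicity. Since $\int G_1\,d\mu_t=\sigma\Theta(t)$, the multiplicity is $\Theta$.

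If $\Theta\le1+k$, then $\Theta\le1+2k$. Otherwise we take $a=\Theta-1-k$ in~\eqref{count}. The sum equals $\Theta(\Theta-1)/2$, and again $\Theta\le1+2k$. It remains to let $k\downarrow\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{hull}$]
Wang~\cite[Theorem~11.1]{W} proved that a solution with $\Theta=1$ is planar. So Theorem~\ref{density} gives $\kappa\ge1/\sqrt2$ in the original variables. The maximum in the definition of $\kappa$ is the support function of the convex hull, and the inclusion follows. Optimality follows from Theorem~\ref{examples}.
\end{proof}

\section{Proof of the logarithmic half-space theorem}\label{sec3}

\subsection{The case $n=2$}
We apply the balancing argument of~\cite{HLSWW} in sectors. Fix $s\in\R$. For $0<\theta<\pi/4$, let $S_\pm$ be the rays from $(0,s)$ with directions $(\pm\cos\theta,-\sin\theta)$ and normals $\nu_\pm=(\pm\sin\theta,\cos\theta)$. In the sector below these rays the hypothesis gives $d(x)\ge c|x|-C$, so $T$ decays exponentially there. The divergence theorem in the two halves of the sector gives
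\[
\int_{S_\pm}T\nu_\pm=\pm V,\qquad V=\int_{-\infty}^sT(0,x_2)e_1\,dx_2 .
\]
Hence
\[
\int_{S_+}T\nu_+\cdot\nu_++\int_{S_-}T\nu_-\cdot\nu_-=2V_1\sin\theta .
\]
The integrands are nonnegative and $V$ does not depend on $\theta$. Letting $\theta\to0$, Fatou's lemma shows that $\tau=0$ on $\{x_2=s\}$. Since $s$ is arbitrary, $u_1\equiv0$ and $Q\equiv0$. Thus $u=\tanh(\pm x_2+a)$.

\subsection{The case $n\ge3$}
The hypothesis can be written as
\[
\{u=0\}\subset\{x_n\ge b(x')\},\qquad b(x')=\omega(|x'|)-\tfrac12\ln(1+|x'|),
\]
where $\omega$ is constant if $n=3$, and $\omega(r)\to+\infty$ if $n\ge4$. Replacing $\omega$ by a smaller function, we may assume that it is nondecreasing and $1$-Lipschitz. Theorem~\ref{density} gives $\Theta\in\{1,2\}$. If $\Theta=1$, then $u$ is planar by~\cite{W}, and its zero level set must be horizontal.

We assume from now on that $\Theta=2$, and look for a contradiction. Condition~\eqref{hyp} holds with $k=2/3$ for all large $R$, in fixed coordinates. We first improve~\eqref{lower}.

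\begin{lemma}\label{moment}
For $t\ge1$ we have $2-\Theta(t)\le Ct^{-3/4}$ and $\big|\int x_n\E G_t\big|\le C$.
\end{lemma}

\begin{proof}
Let $X(t)=\int x_n^2\E G_t$ and, for large $R$,
\[
S(R)=\max\{|y_n|:u(y)=0,\ |y|\le R\},\qquad A(R)=\sup_{r\ge R}\frac{S(r)}r\le1 .
\]
By considering a zero closest to $x$, we get $|x_n|\le A(R)(R+|x|)+2d(x)$. Moreover $\int d^2\E G_t\le C\ln^2t$ for large $t$, since $d^2\E\le Ct^{-2}$ where $d\ge2\ln t$. Therefore
\begin{equation}\label{X}
X(2R^2)^{1/2}\le C\big(A(R)R+\ln R\big).
\end{equation}

Let $y$ be a zero with $|y|\le R$ and $y_n\ge4R^{1/4}$, and let $\psi(s)=(s-R^{1/4})_+$. In $B_1(y)$ we have $|w|\le1$, hence $\E\ge c$. Proposition~\ref{mono} gives
\[
c\,y_n\le\int\psi\,\E\,G_1(\cdot-y)\le\int\psi\,\E\,G_{R^2}(\cdot-y)\le C\int_{\{x_n\ge R^{1/4}\}}x_n\,\E\,G_{2R^2}.
\]
Since $a$ is arbitrary in~\eqref{above}, $\int_{\{x_n\ge R^{1/4}\}}\E G_{2R^2}\to0$. By the Cauchy-Schwarz inequality, $y_n\le o(1)X(2R^2)^{1/2}$. All zeros in $\overline{B_R}$ also satisfy $y_n\ge-\ln R$. So~\eqref{X} gives
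\[
S(R)/R\le CR^{-3/4}+\tfrac12A(R)\quad\text{for all large }R.
\]
Since $A$ is nonincreasing, taking the supremum over larger radii yields $A(R)\le CR^{-3/4}$. Thus $X(t)\le Ct^{1/4}$, and~\eqref{tilt} with $\psi=s^2$ gives $\int\tau G_t\le Ct^{-3/4}$.

Finally, $Q\le\tau$ and $(x\cdot\nabla u)^2\le2|x|^2\tau+2x_n^2\E$. Hence
\[
\int\Big(1+\frac{|x|}{\sqrt t}\Big)D_t\le C\int\Big(\frac\tau t+\frac{x_n^2\E}{t^2}\Big)G_{2t}\le Ct^{-7/4}.
\]
We conclude by integrating~\eqref{formula} with $\psi=1$ and with $\psi(s)=s$.
\end{proof}

We now use the notation~\eqref{param} with $k=2/3$ and $a=1$, and we set
\[
Z(x')=(1+|x'|)^2\int_{I^*}\frac{\tau(x',s)}{(1+s^2)^{3/2}}\,ds,\qquad Y(x')=\omega(|x'|)-\tfrac14\ln Z(x').
\]

\begin{lemma}\label{flux}
Along a suitable sequence $R\to+\infty$, we have $\int(-Y)_+\,d\gamma_t\le C$ and $\gamma_t(\{Y\le M\})\to0$ for every $M\in\R$.
\end{lemma}

\begin{proof}
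Let $\psi(s)=\sqrt{1+s^2}-s$. Then $0<\psi\le1+2(-s)_+$ and $\psi''=(1+s^2)^{-3/2}$. By~\eqref{formula} and~\eqref{below},
\[
\int_1^t\!\int\psi''\tau\,G_{t'}\,dx\,dt'\le\int\psi\,\E\,G_t\le C\ln t .
\]
So $t\int\psi''\tau G_{2t}\le C$ along a sequence $t\to+\infty$, and along this sequence $\int Z\,d\gamma_t\le C$. The first claim follows, since $(-Y)_+\le C+Z$. For $n\ge4$ the second follows from Chebyshev's inequality, because $\omega\to+\infty$ and $\gamma_t(K)\to0$ for bounded sets $K$.

If $n=3$, then $4\pi tG_t\uparrow1$, so $\psi''\tau\in L^1(\R^3)$. The functions $(1+|x'|)^2G_t(x',0)$ are uniformly bounded and tend to $0$ pointwise. Hence $\int Z\,d\gamma_t\to0$, which gives the second claim in this case.
\end{proof}

\begin{proof}[End of the proof of Theorem~$\ref{main}$]
We claim that, in the notation of Lemma~\ref{slice},
\begin{equation}\label{claim}
\sum_iW_i\le\sigma\big(2L-\min\{L/3,\,Y,\,4Y\}\big)+C\quad\text{on }\mathcal G .
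\end{equation}
By~\eqref{Wi}, $W_1\le\frac53\sigma L+C$, and $W_i\le C$ for $i\ge3$. So we may assume that $J_2$ exists. Let $s_*$ be a critical point between $J_1$ and $J_2$, and put
\[
m=|w(x',s_*)|,\qquad y=b(x')+m .
\]
Since $J_1$ contains a zero and $|w_n|\le1$, we have $s_*\ge y$, and $s\ge s_*+m-|w|$ on $J_2$. If $s_*+m\ge L$, then $W_2\le C$ by~\eqref{Wb}, and~\eqref{claim} holds.

Suppose that $s_*+m<L$. Since $b$ is Lipschitz,~\eqref{decay} gives $s\ge b(x')-C(1+|w|)$ on $J_1$. Applying~\eqref{Wb} to both intervals, we get
\[
W_1+W_2\le\sigma(2L-y-s_*)+C .
\]
By~\eqref{crit}, $e^{-4m}\le C(1+s_*^2)^{3/2}(1+|x'|)^{-2}Z$. Since $\ln(1+s^2)\le|s|$, it follows that
\[
y\ge Y-\tfrac38|s_*|-C .
\]
If $s_*\ge0$, then $y+s_*\ge Y-C$. If $s_*<0$, then $|s_*|\le-y$, so $\frac58y\ge Y-C$ and $y+s_*\ge\frac52y\ge4Y-C$. This proves~\eqref{claim}.

On the other hand, Lemma~\ref{moment} gives $\int(L-x_n)_+\E G_t\ge2\sigma L-C$. With~\eqref{sumW} and~\eqref{claim}, this yields
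\[
\int_{\mathcal G}\min\{L/3,\,Y,\,4Y\}\,d\gamma_t\le C .
\]
But $\gamma_t(\mathcal G)\to1$, so the left-hand side tends to $+\infty$ along the sequence of Lemma~\ref{flux}. This contradiction proves the theorem.
\end{proof}

\section{Solutions with two logarithmic ends: proof of Theorem~\ref{examples}}\label{sec4}

In this section $n\ge3$, $r=|x'|$ and $z=x_n$. Let $\mathcal K$ be the convex set of continuous functions $v:\R^n\to[-1,1]$ which depend only on $(r,|z|)$, are nondecreasing in $r$, and are nonincreasing in $|z|$.

\begin{lemma}\label{exist}
For $0<\eps\le1/2$ there is a solution $u\in\mathcal K$ such that $u(0)=1-\eps$, $u_z>0$ in $\{z<0\}$, and $u(r,\pm\infty)=-1$ for all $r$.
\end{lemma}

\begin{proof}
Let $j\ge1$ and let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,j]$ and $\chi=1$ on $[j+1,+\infty)$. For $s\in[0,1]$ set
\[
\mathcal T_sv=(5-\Delta)^{-1}\big[5v-F'(v)+s\chi(r)(1-v)-(1-s)\chi(|z|)(1+v)\big].
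\]
The bracket is nondecreasing in $v\in[-1,1]$ and in $r$, is nonincreasing in $|z|$, and lies in $[-5,5]$. The heat semigroup preserves $\mathcal K$, hence so does $\mathcal T_s$. Let $\Pi$ be the projection of $\R$ onto $[0,1]$. The map
\[
(v,s)\mapsto\big(\mathcal T_sv,\ \Pi(s+1-\eps-v(0))\big)
\]
is continuous and has relatively compact image for locally uniform convergence. By the Schauder-Tychonoff theorem it has a fixed point $(v,s)$.

Suppose that $s\in\{0,1\}$. Put $\bar v(r)=v(r,\infty)$ if $s=1$, and $\bar v(r)=-v(\infty,r)$ if $s=0$. Then $\bar v$ is a nondecreasing solution of
\[
\bar v''+\frac{s(n-2)}r\,\bar v'=F'(\bar v)-\chi\,(1-\bar v),\qquad\bar v'(0)=0 .
\]
For $r\ge j+1$ the right-hand side vanishes only when $\bar v=1$, so $\bar v(\infty)=1$. The function $\frac12\bar v'^2-F(\bar v)$ is nonincreasing, is nonpositive at $0$, and tends to $0$. So it vanishes identically, which forces $\bar v\equiv1$. Thus $v\equiv1$ if $s=1$, and $v\equiv-1$ if $s=0$. Neither is a fixed point. Hence $0<s<1$ and $v(0)=1-\eps$.

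Letting $j\to+\infty$, we get a solution $u\in\mathcal K$ with $u(0)=1-\eps$. Since $u_{zz}(0)\le\Delta u(0)<0$, the strong maximum principle gives $u_z>0$ in $\{z<0\}$. Where $|u|\le1/2$ we have $-\Delta u_z\ge u_z/2$ in this half-space. Therefore
\begin{equation}\label{noball}
\{|u|\le1/2,\ z<0\}\ \text{ contains no ball of radius }C(n).
\end{equation}
The limit of $u(r,\infty)$ as $r\to+\infty$ is a zero of $F'$. It is not $0$ by~\eqref{noball}. It is not $1$, since the argument above with $\chi=0$ would give $u\equiv1$. So it is $-1$.
\end{proof}

It follows that $\{u=0\}=\{|z|=f(r)\}$, with $f$ smooth, positive and nondecreasing. We work in $\{z\le0\}$. We write $h_0,w_0,\tau_0$ for the restrictions of $h,w,\tau$ to $\{z=0\}$. Then $h_0$ is nonincreasing and $\frac12h_0^2\le\tau_0\le h_0^2$. Integrating the identity $\partial_z\tau={\rm div}'(u_z\nabla'u)$ gives the balancing formula
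\begin{equation}\label{p}
p(r):=\int_{-\infty}^0u_ru_z\,dz=r^{2-n}\int_0^r\tau_0(s)\,s^{n-2}\,ds .
\end{equation}
In particular $u_r\not\equiv0$, so $u_{x_1}>0$ in $\{x_1>0\}$.

Set $\rho=r+1/\eps$. From now on $\eps$ is small and constants are independent of $\eps$. Limits as $\rho\to+\infty$ are uniform, so they cover both $\eps\to0$ and $r\to+\infty$. Let $\mathcal N=\{h\ge1/6\}$ and $\mathcal L=-\Delta+F''(u)=-\Delta+4-6h$. From $\Delta h=4h-4h^2-2|\nabla u|^2$ and $\Delta(h^2)\ge2h\Delta h$ we get
\begin{equation}\label{barrier}
(\Delta-4)(h+3h^2)\ge0,\qquad\mathcal L(h-h^2)\ge h^2\qquad\text{outside }\mathcal N .
\end{equation}

\begin{lemma}\label{basic}
The following properties hold.
\begin{itemize}
\item[(a)] $h_0\le C/\rho$.
\item[(b)] The translates of $u$ centred at $(x',-f(r))$ converge to $\tanh z$ in $C^2_{loc}$ as $\rho\to+\infty$, and $h\le Ce^{-|z+f(r)|/2}$ in $\{z\le0\}$.
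\item[(c)] $u_r\le Cp$ in $\mathcal N$, and $f'\le Cp$.
\item[(d)] $e^{-2f}\le h_0\le Ce^{-2f}$.
\item[(e)] $p\le Cr/\rho^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) As in~\cite{WW}, we use stability to separate the layers. Since $u_{x_1}>0$, $u$ is stable in $\{x_1>0\}$. By even reflection, $\mathcal Q(\xi)=\int_{\{z<0\}}|\nabla\xi|^2+F''(u)\xi^2$ is nonnegative for all $\xi\in H^1(\{z<0\})$ supported in $\{x_1>0\}$. Take $\xi=\varphi u_z+s\varphi\eta$, where $s>0$, $\eta=(1+z)_+h$, and $\varphi=\varphi(x')$ is smooth with compact support in $\{x_1>0\}$. This is admissible by interior estimates, since $\int_{-\infty}^0u_z^2\,dz\le\int_{-\infty}^0hu_z\,dz\le\sigma$. We have $\mathcal Lu_z=0$, $u_z(r,0)=0$ and $|\eta|+|\nabla\eta|\le Ch_0$. Hence, with integrals over $\{z=0\}$,
\begin{gather*}
\mathcal Q(\varphi u_z)\le\sigma\int|\nabla\varphi|^2,\qquad\mathcal Q(\varphi\eta)\le C\int\big(h_0^2\varphi^2+|\nabla\varphi|^2\big),\\
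\mathcal Q(\varphi u_z,\varphi\eta)\le\int u_{zz}h_0\varphi^2+C\int\big(|\nabla\varphi|^2+h_0|\varphi||\nabla\varphi|\big).
\end{gather*}
Since $u_{zz}=-2uh-\Delta'u$,
\[
\int u_{zz}h_0\varphi^2=-\int2u\,(h_0^2+u_r^2)\varphi^2+2\int h_0\varphi\,\nabla\varphi\cdot\nabla'u,
\]
and $2u\ge1$ on $\{z=0\}$. For a small fixed $s$, the inequality $\mathcal Q(\xi)\ge0$ thus gives $\int h_0^2\varphi^2\le C\int|\nabla\varphi|^2$. Choosing $\varphi$ at scale $r$ with support in $\{|x'|<r\}$, we get $h_0(r)\le C/r$. Also $h_0\le2\eps$, and (a) follows. By~\eqref{p}, this proves (e) for $n\ge4$, and it gives $p\le C\rho^{-1}\ln\rho$ for all $n\ge3$.

(b) By (a), $f\ge w_0\to+\infty$ and $p\to0$ as $\rho\to+\infty$. So any limit $U$ of the translates satisfies $U(0)=0$, $U_z\ge0$ and $U_z|\nabla'U|\equiv0$. By the strong maximum principle, either $U_z\equiv0$ or $U=\tanh z$. Hence, for small $\eps$, the continuous function $u_z(r,-f(r))$ takes no value in $[1/3,2/3]$. At $r=0$ the first alternative cannot occur: $U$ would be a radial solution in $\R^{n-1}$ vanishing at the origin, hence $U\equiv0$, contradicting~\eqref{noball}. So $u_z(r,-f(r))>2/3$ for all $r$, and only the second alternative occurs. In particular $f'\le1$, and the bound on $h$ follows from~\eqref{decay}.

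(c) Viewed as a function on $\R^{n+1}\times\R$ which is radial in the first variable, $u_r/r$ is a nonnegative solution of $\Delta\xi=F''(u)\xi$. By (b), $|z+f|\le C$ in $\mathcal N\cap\{z\le0\}$. So (c) follows from the Harnack inequality, (b) and the definition of $p$.

(d) The lower bound follows from $w_0\le f$. Let $l=\rho^{1/3}$. By (b) and (c), for a suitable $C_0$ the cylinder $\{|y'-x'|<l,\ |z|<f(r)-C_0\}$ does not meet $\mathcal N$. By~\eqref{barrier}, in this cylinder
\[
h+3h^2\le\frac{\cosh2z}{\cosh(2f(r)-2C_0)}+Ce^{-l}\,\Gamma\big(\cdot-(x',0)\big).
\]
So $h_0\le Ce^{-2f}+Ce^{-l}$. Now (b) gives $f(0)\le C|\ln\eps|$, and then (c) gives $f\le C\ln^2\rho$. Thus $e^{-l}\le Ce^{-2f}$.

(e) Let $n=3$. Put $\Phi(s)=\int_{-1}^s(1-\xi^2)\,d\xi$ and $M(r)=\int_{-\infty}^0\Phi(u)\,dz$. By (b) and dominated convergence,
\begin{equation}\label{M}
M=\sigma f+o(1)\ \text{ as }\rho\to+\infty,\qquad M'=\int_{-\infty}^0hu_r\,dz\ge p .
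\end{equation}
The function $rp$ is nondecreasing. If it equals $\sigma$ at some $r_1$, then $f(r)\ge f(r_1)+\ln(r/r_1)-C$ for $r\ge r_1$. By (d) and (a), $h_0(r)\le Cr_1/r^2$ there, and~\eqref{p} gives $rp\le\sigma+C$. So $rp\le C$ in all cases. Since also $p\le C\eps^2r$, (e) follows.
\end{proof}

By (c), (d) and (e),
\begin{equation}\label{f}
f(0)=\tfrac12|\ln\eps|+O(1),\qquad0\le f'\le C/\rho,\qquad f(r)-f(0)\le C\ln(1+\eps r).
\end{equation}

\subsection{The case $n\ge4$}
By (a) and (d), $\zeta(r)=f(r)-\frac12\ln r$ is bounded below. Split the integral in~\eqref{p} at $\theta r$, where $0<\theta<1$. By (a), (c), (d) and~\eqref{f},
\[
rf'(r)\le C_1\theta^{n-3}+Cr^2h_0(\theta r)^2\le C_1\theta^{n-3}+C_\theta\,e^{-4\zeta(r)} .
\]
Choose $\theta$ with $C_1\theta^{n-3}\le1/4$. Then $r\zeta'\le-\frac14+C_\theta e^{-4\zeta}$, so $\zeta$ is also bounded above on $[1,+\infty)$. This proves the first part of Theorem~\ref{examples}.

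\subsection{The case $n=3$}
We need sharp bounds for the horizontal derivatives. We use the standard fact (see~\cite{DKW}) that the bounded entire solutions of $\Delta\xi=F''(\tanh z)\xi$ are the multiples of $\cosh^{-2}z$.

\begin{lemma}\label{deriv}
With $\tilde h=h+e^{-\rho/4}$, we have $|\nabla'u|\le C\tilde h/\rho$ and $|D'^2u|\le C\tilde h/\rho^2$.
\end{lemma}

\begin{proof}
Suppose that $|\xi|\le C$ and $|\mathcal L\xi|\le\Lambda h^2+Ce^{-l}$ in $B_l(x)$, and that $|\xi|\le\Lambda$ in $\mathcal N\cap B_l(x)$. By~\eqref{barrier}, $8\Lambda(h-h^2)+C'e^{-l}\Gamma(\cdot-x)$ is a barrier in $B_l(x)\setminus\mathcal N$, where $F''(u)\ge3$. Hence
\begin{equation}\label{comp}
|\xi(x)|\le8\Lambda h(x)+C'e^{-l}.
\end{equation}
With $l=\rho/2$, properties (c) and (e) give $|\nabla'u|\le C(h/\rho+e^{-\rho/2})$. For $i,j\le2$ it follows that
\[
|\mathcal Lu_{ij}|=12|uu_iu_j|\le C(h^2/\rho^2+e^{-\rho}).
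\]
By~\eqref{comp} again, it suffices to show that $\rho^2|D'^2u|$ is bounded in $\mathcal N$.

Suppose not. Then, for a sequence of solutions and of points $x\in\mathcal N\cap\{z<0\}$, the numbers $\Lambda=|D'^2u(x)|$ satisfy $\rho^2\Lambda\to+\infty$. Put $l=\Lambda^{-1/2}=o(\rho)$. As in~\cite{PQS}, we may assume that $|D'^2u|\le4\Lambda$ in $\mathcal N\cap B_l(x)$. Indeed, otherwise we move to a point where this fails and repeat. The process stops because $D^2u$ is bounded, and the total displacement is at most $2l$. By (b), $\Lambda\to0$. By~\eqref{comp}, $|D'^2u|\le C\Lambda$ in $B_{l/2}(x)$.

Rotate so that $x=(r,0,z)$. Along a subsequence, the translates of $u_{ij}/\Lambda$ centred at $(r,0,-f(r))$ converge to $c_{ij}\cosh^{-2}z$, with $(c_{ij})\ne0$. At $x$ we have $u_{12}=0$ and $u_{22}=u_r/r=O(\rho^{-2})$, so $c_{12}=c_{22}=0$. Next, the function $\Xi=\frac12(h^2-u_z^2)$ satisfies
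\begin{equation}\label{Xi}
\partial_z\Xi=u_z\Delta'u,\qquad\Xi(r,-\infty)=0,\qquad\Xi(r,0)=h_0^2/2 .
\end{equation}
Hence $\int_{-\infty}^0u_z\Delta'u\,dz=O(\rho^{-2})=o(\Lambda)$. By (b), the part of this integral outside $B_{l/2}(x)$ is $O(e^{-l/4})=o(\Lambda)$. Dominated convergence gives $c_{11}+c_{22}=0$, a contradiction.
\end{proof}

Put $q=h-u_z\in[0,h]$, so that $\Xi=\frac12q(h+u_z)$. For $z\le-f$, Lemma~\ref{deriv} and~\eqref{Xi} give $q\le C\tilde h/\rho^2$. Since also $q\le h$ and $u_r\le h$, we obtain
\begin{equation}\label{out}
q\le C\sqrt h/\rho^2,\quad u_r\le C\sqrt h/\rho,\quad|\Delta'u|\le C/\rho^2\qquad\text{for }z\le-f.
\end{equation}
For $-f\le z\le0$ we have $h\ge h_0\ge\rho^{-C}$, so $\tilde h\le Ch$. There also $\int_z^0hu_z\le C(h^2-h_0^2)$. Hence
\begin{equation}\label{in}
\begin{gathered}
qh\le C/\rho^2,\qquad u_r\le Ch/\rho,\qquad|\Delta'u|\le Ch/\rho^2,\\
|\Xi-h_0^2/2|\le C(h^2-h_0^2)/\rho^2\qquad\text{for }-f\le z\le0 .
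\end{gathered}
\end{equation}
Define $k$ by
\[
\sigma k=\lim_{r\to+\infty}rp(r)=\int_0^\infty\tau_0\,r\,dr,
\]
and let $V(y)=(1+\frac34|y|^2)^{-1}$ for $y\in\R^2$.

\begin{lemma}\label{limit}
As $\rho\to+\infty$,
\begin{equation}\label{slope}
p=\sigma f'+o(\rho^{-1}),\qquad\int_{-\infty}^0u_r^2\,dz=\sigma f'^2+o(\rho^{-2}).
\end{equation}
As $\eps\to0$, for fixed $s\in(0,1)$ and locally uniformly in $y$,
\begin{equation}\label{V}
\frac{h_0(|y|/\eps)}{\eps}\to2V(y),\qquad w\Big(\frac y\eps,-sf(0)\Big)-(1-s)f(0)\to-\tfrac12\ln V(y).
\end{equation}
Moreover $\liminf_{\eps\to0}k\ge1$, and $f(r)-k\ln r$ has a finite limit as $r\to+\infty$.
\end{lemma}

\begin{proof}
Along subsequences, the translates of $\rho u_{x_1}$ centred at $(r,0,-f(r))$ converge to $c\cosh^{-2}z$, where $c=\lim\rho f'$. By~\eqref{out}, \eqref{in} and (b), dominated convergence gives~\eqref{slope}.

By~\eqref{in}, $w_z=(1+O(\rho^{-2}))(1-h_0^2/h^2)^{1/2}$ for $-f\le z\le0$. Since $f\le C\ln\rho$, this gives
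\[
|z|=\int_0^{w_0-w}\Big(1-\frac{\cosh^4(w_0-\xi)}{\cosh^4w_0}\Big)^{-1/2}d\xi+o(1)\quad\text{as }\rho\to+\infty .
\]
The quotient tends to $e^{-4\xi}$, and it is at most $e^{-2\xi}$ by convexity of $\ln\cosh$. So, if also $|z|\to+\infty$, then $w=w_0+z+c_0+o(1)$ for an absolute constant $c_0$. Taking first $z=-f$, we find
\begin{equation}\label{w}
w_0=f-c_0+o(1),\qquad w=f+z+o(1).
\end{equation}
By~\eqref{f}, the functions $f(\cdot/\eps)-f(0)$ are equi-Lipschitz. Let $\bar f$ be a limit as $\eps\to0$. Since $h_0(0)\sim2\eps$, \eqref{w} gives $h_0(\cdot/\eps)/\eps\to2e^{-2\bar f}$. By~\eqref{in}, $\tau_0\sim h_0^2/2$. Then~\eqref{p} and~\eqref{slope} give
\[
\sigma\xi\bar f'(\xi)=\int_0^\xi2e^{-4\bar f(s)}s\,ds,\qquad\bar f(0)=0 .
\]
The unique solution is $\bar f(\xi)=\frac12\ln(1+\frac34\xi^2)$. With~\eqref{w}, this proves~\eqref{V}. Since $rp$ is nondecreasing and $\xi\bar f'(\xi)\to1$, we also get $\liminf k\ge1$.

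Finally, fix $\eps$ so small that $k>3/4$. By~\eqref{slope}, $f\sim k\ln r$. So $\tau_0=O(r^{-3})$ by (d), and $p=\sigma k/r+O(r^{-2})$. By~\eqref{out} and~\eqref{in}, $M'-p=\int qu_r\,dz=O(r^{-3}\ln r)$. Thus $M-\sigma k\ln r$ converges, and by~\eqref{M} so does $f-k\ln r$.
\end{proof}

\begin{proof}[End of the proof of Theorem~$\ref{examples}$]
Let $E(r)=\frac12\int_{-\infty}^0(h^2+u_z^2)\,dz$ and $J(r)=\frac12\int_{-\infty}^0u_r^2\,dz$. The equation gives $E'=\int u_r\Delta'u\,dz=J'+2J/r$. This is the Pohozaev identity
\begin{equation}\label{poho}
\big(r^2(E-\sigma-J)\big)'=2r(E-\sigma).
\end{equation}

To compute $E$, note that $q_z=2uq+\Delta'u$ and $h_z=-2u(h-q)$. These give
\[
\partial_z\big(q^2+hq^2-\tfrac13q^3\big)=2u(2+h)q^2+(2+2h-q)\,q\,\Delta'u=4q^2-2P,
\]
where
\[
P=(1-u)^2(2+u)\,q^2-\big(1+h-\tfrac q2\big)\,q\,\Delta'u .
\]
Put $v=1-u(r,0)$, so that $q(r,0)=h_0=2v-v^2$. Since $\frac12(h^2+u_z^2)=\frac12q^2+hu_z$, we have $E-\sigma=\frac12\int q^2dz-v^2+\frac13v^3$. Also $\tau_0=\frac12h_0^2+O(\rho^{-4})$. Therefore
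\[
4(E-\sigma)+\tau_0=\int_{-\infty}^0P\,dz+\Big(h_0^2+\frac{h_0^3}3-4v^2+\frac{4v^3}3\Big)+O(\rho^{-4}).
\]
In the bracket the terms of order $v^2$ and $v^3$ cancel, so the bracket is $O(\rho^{-4})$. By~\eqref{out}, $\int_{-\infty}^{-f}|P|\,dz\le C\rho^{-4}$. By~\eqref{in}, $|P|\le C\rho^{-4}$ for $-f\le z\le0$. In particular $r^2(E-\sigma)\to0$ as $r\to+\infty$. By~\eqref{slope}, $r^2J\to\sigma k^2/2$. So~\eqref{poho} gives $\int_0^\infty4(E-\sigma)\,r\,dr=-\sigma k^2$. By~\eqref{f}, the integral of $|P|$ over $\{-f(r)<z<-f(0)\}$ is $O(\eps^2)$. We arrive at
\begin{equation}\label{key}
2\pi\sigma k(1-k)=\eps^2f(0)\int_0^1\!\!\int_{\R^2}\eps^{-4}P\Big(\frac y\eps,-sf(0)\Big)\,dy\,ds+O(\eps^2),
\end{equation}
where the integrand is bounded by $C(1+|y|)^{-4}$.

Fix $s\in(0,1)$, evaluate all functions at $(y/\eps,-sf(0))$, and let $\eps\to0$. By~\eqref{V} and~\eqref{in}, locally uniformly in $y$,
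\[
u\to1,\qquad h_0/h\to0,\qquad u_z/h\to1,\qquad qh/\eps^2\to2V^2 .
\]
So the first term of $\eps^{-4}P$ tends to $3V^4$. Let $V_\eps$ be the function $1-u$ divided by its value at $y=0$. By~\eqref{V}, $V_\eps\to V$ locally uniformly. Moreover
\[
\frac{\Delta'u}{\eps^2h}=-\frac{\Delta V_\eps}{(1+u)V_\eps}.
\]
The left-hand side is bounded by~\eqref{in}. Hence $\Delta V_\eps$ is locally bounded and converges weakly to $\Delta V$. So the second term of $\eps^{-4}P$ tends weakly to $V\Delta V$. Since $\Delta\ln V=-3V^2$, the double integral in~\eqref{key} tends to
\[
\int_{\R^2}\big(3V^4+V\Delta V\big)=\int_{\R^2}|\nabla V|^2=\frac{2\pi}3 .
\]
With $\sigma=4/3$ and $f(0)\sim\frac12|\ln\eps|$, we get $k(1-k)\sim\frac18\eps^2|\ln\eps|$. Since $\liminf k\ge1$, it follows that $1-k\sim\frac18\eps^2|\ln\eps|$. In the original variables $k_\eps=\sqrt2\,k$, which proves the theorem.
\end{proof}

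By Lemma~\ref{basic}(b), $u-\tanh(f(r)-|z|)\to0$ uniformly in $z$ as $r\to+\infty$. So, in the original variables, $-u$ is a two-end solution with growth rate $k_\eps<\sqrt2$ in the exact sense of~\cite{GLW}.

\end{document}
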